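\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation}{Standing Notations}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}\newcommand{\bA}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cE}{\mathcal{E}}
\newcommand{\cY}{\mathcal{Y}}\newcommand{\cU}{\mathcal{U}}
\newcommand{\cD}{\mathcal{D}}\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\Br}{Br}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

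\title[Swan's obstruction over $\bC$]{Swan's obstruction for fields of invariants\\ over the complex numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a finite group $G$, let $\bC(G)$ be the field of invariants of its regular representation. The standard tools for distinguishing these fields up to stable isomorphism are the unramified Brauer group, higher unramified cohomology, zero-cycles and $R$-equivalence. We show that no invariants of this kind can complete the classification. For every prime $p\geq 5$ we construct finite solvable groups $G_0,G_1,\ldots$ such that the fields $\bC(G_j)$ fall into infinitely many stable isomorphism classes, although every functor which inverts purely transcendental extensions takes the same value on all of them. The fields are distinguished by the flasque class of Swan and Voskresenskii. We show that its reduction modulo $p$ can be recovered, up to finite ambiguity, from the stable isomorphism class of a suitable field of invariants over $\bC$.
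\end{abstract}

\maketitle

\section{Introduction}

Let a finite group $G$ permute the variables $x_g$ $(g\in G)$ by left translation, and for a field $k$ write $k(G)=k(x_g:g\in G)^G$. Noether's problem is to decide whether $k(G)$ is rational over $k$. Over $\bC$ the answer is positive for abelian groups, by Fischer's theorem, and for alternating groups, by recent work of Scavia, Tschinkel and Zhang \cite{STZ26}. In general it is negative.

\begin{theorem}[Saltman \cite{Sal84}, Bogomolov \cite{Bog88}]\label{thB}
The unramified Brauer group $\Br_{\rm nr}(\bC(G))$ is the group $B_0(G)$ of classes in $H^2(G,\bC^\times)$ which vanish on all abelian subgroups. For every prime $p$ there is a $p$-group with $B_0(G)\neq0$.
\end{theorem}

This leads to the problem of classifying the fields $\bC(G)$ up to {\it stable isomorphism}, that is, up to $\bC$-isomorphism after adjoining variables. Isoclinic groups give stably isomorphic fields (Bogomolov and B\"ohning \cite{BB13}). The next theorem shows that there are further coincidences.

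\begin{theorem}[Hoshi \cite{Hos16}]
For the groups $G$ of order $128$ with $B_0(G)\neq0$, which form eleven isoclinism families, $\bC(G)$ is stably isomorphic to one of three explicit fields. Their unramified Brauer groups are $C_2$, $C_2$ and $C_2\times C_2$.
\end{theorem}

Hoshi suggested computing the higher unramified cohomology \cite{CTO89} of the first two fields, should they not be stably isomorphic. Peyre \cite{Pey08} had shown that degree three sees more of $\bC(G)$ than degree two. It is natural to ask whether the classification can always be achieved in this way. We allow the largest reasonable supply of invariants.

\begin{definition}
A {\it functorial invariant} is a functor, covariant or contravariant and with values in any category, on the category of finitely generated fields over $\bC$ and $\bC$-embeddings, which turns purely transcendental extensions into isomorphisms.
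\end{definition}

Examples are unramified cohomology in any degree and with any coefficients, and $\CH_0(X_L)$ and $X(L)/R$, where $X$ is a smooth projective model and $L$ is any extension of $\bC$.

Over $\bQ$ such invariants do not suffice. They cannot distinguish $\bQ(C_{47})$ from $\bQ$, yet $\bQ(C_{47})$ is not stably rational (Swan \cite{Swa69}, see also \cite{Vos98}). The obstruction is the Galois module $\Pic\overline X$ modulo permutation modules, which disappears over an algebraically closed field. For general complex varieties the following was proved very recently.

\begin{theorem}[Gong, Liang and Xu \cite{GLX26}]
There is a smooth projective complex sixfold which is retract rational and not stably rational.
\end{theorem}

Their proof lets the variety degenerate in a family, until a curve of genus at least two appears whose function field replaces $\bQ$. The field $\bC(G)$ has no moduli, so this method does not apply to it. The main theorem of this paper is the following.

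\begin{theorem}\label{thmain}
Let $p\geq5$ be a prime and let $\Gamma=\left\{\left(\begin{smallmatrix}a&b\\0&1\end{smallmatrix}\right)\right\}\subset GL_2(\bF_p)$ act on $A=\bF_p^2$. There is a $p$-group $P$ of class two with an action of $\Gamma$ such that the groups $G_j=(A^j\times P)\rtimes\Gamma$ $(j\geq0)$ have the following properties.\\
{\rm (i)} Every functorial invariant turns the inclusion $\bC(G_0)\subset\bC(G_j)$ into an isomorphism;\\
{\rm (ii)} For each $i$, there are only finitely many $j$ such that $\bC(G_i)$ and $\bC(G_j)$ are stably isomorphic.

In particular, infinitely many stable isomorphism classes of fields $\bC(G)$ have the same unramified cohomology in all degrees, and the same zero-cycles and $R$-equivalence classes over all extensions of $\bC$.
\end{theorem}

We deduce this from a result for arbitrary $\Gamma$, which says that Swan's obstruction modulo $p$ can be made to survive over $\bC$.

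\begin{definition}\label{defrho}
Let $\Gamma$ be a finite group. Let $\mathcal K_p(\Gamma)$ be the Grothendieck group of finite $\bF_p[\Gamma]$-modules with respect to direct sums, modulo the classes of permutation modules. Let $A$ be a finite $\Gamma$-module. Embed it in a complex torus whose character lattice is $\bZ[\Gamma]$-free, let $\Theta_A$ be the quotient torus, and let $\overline\Theta_A$ be a $\Gamma$-equivariant smooth projective toric compactification. Put
\[\rho_p(A)=[\Hom(\Pic\overline\Theta_A,\bF_p)]\in\mathcal K_p(\Gamma).\]
This is the dual of the flasque class, reduced modulo $p$. It is additive in $A$ and independent of the choices (see \cite{CTS77}, \cite{Vos98}).
\end{definition}

\begin{theorem}\label{thgen}
Let $\Gamma$ be a finite group and $p\geq5$ be a prime. There is a $p$-group $P$ of class two with an action of $\Gamma$ having the following property. If $\mathcal S$ is a set of finite $\Gamma$-modules such that the fields $\bC((A\times P)\rtimes\Gamma)$ $(A\in\mathcal S)$ are all stably isomorphic, then $\rho_p$ takes only finitely many values on $\mathcal S$.
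\end{theorem}

The proof imitates real algebraic geometry, where connected components of the real locus are detected by zero-cycles modulo $2$ \cite{CTI81}. In Section 2 we replace $\mathbb R$ by a $p$-adic field $F$ with imperfect residue field. We divide the $F$-points of any smooth projective variety into finitely many ``components'', compatibly with Chow correspondences. In Section 3 we prescribe the values of some unramified Brauer classes. This isolates a component over which the $\Gamma$-torsor is constant, and there the flasque class becomes visible.

Discarding points of degree divisible by $p$ is the idea behind Vishik's isotropic Chow groups \cite{Vis19}. We also use Dwork's generic Taylor expansions and a variant of the valued differential fields of \cite{Sca00}. The group $P$ is of the type used by Saltman and Bogomolov. The count of eigenvalues in Section 4 is the one used in \cite[Proposition 2.2]{GLX26}.

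The result has two limitations. It is not effective: we do not name a particular $j$ for which $\bC(G_j)$ and $\bC(G_0)$ differ. Also, the method needs non-zero unramified Brauer classes. It therefore does not decide whether a retract rational field $\bC(G)$ is always stably rational.

\begin{notation}
We fix a prime $p\geq5$ and identify $\bC$ with $k=\overline{\bQ}_p$. Absolute values are non-archimedean, $v$ is the corresponding valuation with $v(p)=1$, and $\cO_M$ is the valuation ring of $M$. A subscript $s$ denotes a special fiber. Analytic spaces are those of \cite{Ber90}, and intersection theory is as in \cite{Ful98}. We fix a primitive $p$-th root of unity and identify $K_2(M)/p$ with $\Br(M)[p]$ by the Merkurjev--Suslin theorem \cite{MS82}.
\end{notation}

\section{A stable birational invariant over a $p$-adic function field}

Give $K=k(x_1,\ldots,x_m)$ the Gauss norm and the derivations $\partial_i=\partial/\partial x_i$. Let $F$ be the strict henselization of $K$ and $\kappa$ be its residue field. The value group is divisible and $\kappa$ is separably closed. Hence {\it every finite extension of $F$, or of $\kappa$, has degree a power of $p$}. Fix $r\in|k^\times|$ with $r<1$.

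\begin{definition}
Let $0<\varrho\leq1$. A {\it $\varrho$-field} is a valued field $M\supset K$ with commuting derivations extending the $\partial_i$ such that
\begin{equation}\label{eqr}
|\partial^Ia/I!|\leq\varrho^{-|I|}|a|\qquad(a\in M,\ I\in\mathbb N^m).
\end{equation}
\end{definition}

\begin{lemma}\label{lemr}
{\rm (i)} If a multiplicative seminorm on a differential ring satisfies \eqref{eqr}, then its kernel is a differential ideal, and \eqref{eqr} holds in the fraction field of the quotient.\\
{\rm (ii)} Let $M'$ be a finite valued extension of a $\varrho$-field $M$. If the extension of completions is unramified or of degree prime to $p$, then $M'$ is a $\varrho$-field.

In particular, $K$ and $F$ are $1$-fields, and hence $r$-fields.
\end{lemma}

\begin{proof}
Let $\tau(a)=\sum_I\partial^I(a)h^I/I!$ be the Taylor homomorphism. Let $B_M$ be the ring of power series $\sum c_Ih^I$ with $|c_I|\leq\varrho^{-|I|}$. Then \eqref{eqr} says that $\tau(a)\in aB_M$. The ring $B_M$ is complete for the filtration by order in $h$, so Hensel's lemma holds for the constant term map $B_M\to\cO_M$. Thus elements with constant term $1$ are invertible, which gives (i), and they have $l$-th roots when $p\nmid l$.

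For (ii), pass to completions. By the structure of tame extensions we may assume that $M'=M(b)$, where either $M'/M$ is unramified and $b$ is a unit generating the residue extension, or $M'/M$ is totally ramified of prime degree $l\neq p$ and $b^l\in M$. In both cases $\tau(b)\in bB_{M'}$ by Hensel's lemma, and the powers of $b$ form an orthogonal basis. This proves \eqref{eqr} for $M'$.
\end{proof}

Let $Z=\Spec B$ be of finite type over an $r$-field, and let $JB$ be the universal differential algebra generated by $B$ over this field. Let $W(Z)$ be the set of multiplicative seminorms on $JB$ which extend the given absolute value and satisfy \eqref{eqr} with $\varrho=r$. We give it the topology of pointwise convergence. By Lemma \ref{lemr}, its points are represented by points of $Z$ with values in $r$-fields, and the construction glues to separated schemes $Z$.

The space $W(Z)$ is Hausdorff. By \eqref{eqr} and Tychonoff's theorem, the subsets on which a system of affine coordinates is bounded by a given constant are compact. So $W(Z)$ is locally compact, and it is compact if $Z$ is projective.

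For a smooth projective $F$-variety $Z$, let $\cE(Z)$ be the algebra of functions $Z(F)\to\bF_p$ which extend to continuous functions on $W(Z)$.

\begin{proposition}\label{propfin}
{\rm (i)} The algebra $\cE(Z)$ is finite.\\
{\rm (ii)} Let $\mathcal Z$ be an $\cO_F$-scheme of finite presentation with connected special fiber. Assume that it is locally \'etale over an affine space, or over $\{uu'=c\}$ with $0\neq c\in\cO_k$. Then, for any morphism $\mathcal Z_F\to Z$, every $\phi\in\cE(Z)$ is constant on $\mathcal Z(\cO_F)$.
\end{proposition}

\begin{proof}
Let $Z'\subset\bA^N_F$ be a smooth affine variety, defined by $q_1,q_2,\ldots\in\cO_F[X]$, and let $\phi:W(Z')\to\bF_p$ be continuous. We study $\phi$ on the points with coordinates in $\cO_F$.

Choose a complement to the tangent bundle of $Z'$ in the trivial bundle of rank $N$. The map $(z,n)\mapsto z+n$ from its total space to $\bA^N$ is \'etale along the zero section and is the identity there. It is therefore an analytic isomorphism near the compact set $Z'^{\rm an}\cap\{|X|\leq1\}$. Hence, for large $d$, there is an analytic retraction
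\[{\rm ret}:\{X:\ |X|\leq1,\ |q_j(X)|\leq r^d\}\longrightarrow Z'^{\rm an}.\]

Let $\mathcal Q$ be an affinoid over $\widehat F$. Regard $\cO(\mathcal Q)\langle r^{-1}h\rangle$ as a differential $\widehat F$-algebra by means of $\tau$ and $\partial/\partial h_i$. Suppose that $X(h)$ is a vector of power series whose coefficients lie in $\cO(\mathcal Q)$ and have norm at most $1$, and that
\begin{equation}\label{eqjet}
q_j^\tau(X(h))\equiv0\pmod{(h)^d}\quad\text{for all }j.
\end{equation}
Then $q_j^\tau(X(h))$ has norm at most $r^d$, so ${\rm ret}(X(h))$ is a point of $Z'$ with values in this algebra. The Gauss norms of radius $r$ over the points of $\mathcal Q$ satisfy \eqref{eqr}. They give a continuous map $\mathcal Q\to W(Z')$.

Apply this first to the affinoid $\mathcal P$ of all polynomials $X(h)$ of degree less than $d$, with coefficients of absolute value at most $1$, which satisfy \eqref{eqjet}. We get a locally constant function on $\mathcal P$. Now let $z\in Z'(F)$ have coordinates in $\cO_F$. Since $F$ is a $1$-field, $\tau(z)$ has integral coefficients, so its truncation $X_z$ is a point of $\mathcal P$. Apply the construction to $X_z+u(\tau(z)-X_z)$ over the disc $|u|\leq1$. At $u=1$ it gives the point $z$ of $W(Z')$. Thus $\phi(z)$ depends only on the connected component of $\mathcal P$ containing $X_z$. An affinoid has finitely many connected components, and $Z(F)$ is covered by the unit balls of finitely many affine charts. This proves (i).

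For (ii), note that two open subschemes whose special fibers meet have a common $\cO_F$-point. So we may assume that $\mathcal Z\subset\bA^N_{\cO_F}$ is affine, with global \'etale coordinates and connected special fiber. The special fiber is reduced, so the unit ball $\mathcal B$ of $Z'=\mathcal Z_F$ is connected. Let $g$ be a truncated integral power series without constant term (a vector of them in the smooth case). By \'etaleness there is a unique integral jet at $z\in\mathcal B$ with coordinates $u(z)+g$ in the smooth case, and $(u(z)(1+g),u'(z)(1+g)^{-1})$ in the nodal case. This defines a map from the product of $\mathcal B$ and a polydisc to $\mathcal P$. Its image is connected and contains every $X_z$, because $F$ is a $1$-field.
\end{proof}

Extend $\phi\in\cE(Z)$ linearly to zero-cycles, with value $0$ on non-rational closed points. This is compatible with push-forward.

\begin{proposition}\label{propcorr}
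Each $\phi\in\cE(Z)$ factors through $\CH_0(Z)$. If $B$ is smooth and projective and $\Xi\in\CH_{\dim B}(B\times Z)$, then $\Xi^*\phi:=\phi\circ\Xi_*$ belongs to $\cE(B)$.
\end{proposition}

\begin{proof}
Fix a continuous extension of $\phi$ to $W(Z)$. For an $r$-field $M\supset F$ and a closed point $z$ of $Z_M$, put $\phi(z)=\sum_wd_w\,\phi(z,w)$. Here $w$ runs over those extensions of the absolute value which make $M(z)$ an $r$-field, and $d_w$ is the local degree. By Lemma \ref{lemr}, $p$ divides $d_w$ for each omitted $w$. Hence this definition is compatible with push-forward and with enlarging $M$. For $M=F$ it is the previous one.

We claim that if $B'$ is a variety over an $r$-field containing $F$, $V\to B'$ is finite and flat, and $f:V\to Z$ is a morphism, then $b\mapsto\phi(f_*[V_b])$ is continuous on $W(B')$.

We may assume that $B'$ is affine. Let $\mathcal X$ be the space of multiplicative seminorms on $J\cO(B')\otimes_{\cO(B')}\cO(V)$ lying over $W(B')$. For $w\in\mathcal X$ let $d_w$ be the local degree of the fiber, counted with multiplicity. Derivations extend uniquely to algebraic extensions, so $W(V)\to\mathcal X$ is injective. It is also proper, hence a closed embedding, and its image contains every $w$ with $p\nmid d_w$. Let $w_0$ lie over $b_0$. On a small neighborhood $O$ of $w_0$ there is a constant $c$ such that $\phi\circ f=c$ on $O\cap W(V)$. By continuity of roots, the numbers $d_w$ for $w\in O$ over $b$ add up to $d_{w_0}$ when $b$ is near $b_0$. So $O$ contributes $c\,d_{w_0}$ to $\phi(f_*[V_b])$ for all such $b$. This proves the claim.

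The points $0$ and $1$ of $W(\bP^1_M)$ are joined by a path. Indeed, put $\partial_iu=0$ and use the Gauss seminorms on $M[u]$ with center $0$ or $1$ and radius in $[0,1]$. Applying the claim to finite maps from curves to $\bP^1_M$, we see that $\phi$ factors through $\CH_0(Z_M)$.

Finally, choose a birational morphism $B'\to B$, with $B'$ smooth and projective, over which the strict transforms of the dominant components of $\Xi$ are finite and flat. Cycles which do not dominate $B'$ have trivial fibers in $\CH_0$. So $b\mapsto\phi(\Xi_*b)$ becomes continuous on $W(B')$. By the Lang--Nishimura lemma, $W(B')\to W(B)$ is a surjection of compact Hausdorff spaces. Hence the function is continuous on $W(B)$.
\end{proof}

By Proposition \ref{propfin}, $\cE(Z)$ is the algebra of all functions on a finite partition $\pi_0(Z)$ of $Z(F)$. We call its members {\it atoms}. By Proposition \ref{propcorr}, $R$-equivalent points lie in the same atom, and $\pi_0$ is unchanged by blowing up a smooth center or by multiplying by $\bP^1$.

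\begin{definition}
Let $X$ be a smooth projective $F$-variety. A {\it weighted curve} is a pair $(g,\psi)$, where $g:C\to X$ is a morphism from a smooth projective curve and $\psi\in\cE(C)$. A {\it weighted divisor} is a pair $(\Xi,\phi)$, where $Z$ is smooth and projective, $\Xi\in\CH_{\dim X-1}(X\times Z)$ and $\phi\in\cE(Z)$. Their pairing is
\[(\psi\otimes\phi)\bigl((g\times1)^*\Xi\bigr)\in\bF_p.\]
Let $N(X)$ be the $\bF_p$-vector space generated by the weighted curves, modulo the combinations which pair to zero with all weighted divisors. For $c\in\pi_0(X)$, let $N(X,c)$ be the subspace spanned by the maps $g:\bP^1\to X$ with $g(0)\in c$, taken with weight $1$.
\end{definition}

The space $N(X)$ is covariant in $X$. By resolving the components of $\Xi$, we may restrict to weighted divisors given by a morphism $i:D\to X$, with $D$ smooth and projective of dimension $\dim X-1$, and $\phi\in\cE(D)$. We write these as $(D,\phi)$. The pairing is then the value of $\psi\otimes\phi$ on the refined intersection class in $\CH_0(C\times_XD)$.

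\begin{lemma}\label{lemrank}
Let $f_1,f_2:X'\to X$ be morphisms of smooth projective varieties which are $R$-equivalent as points of $X(F(X'))$. Then $f_{1*}-f_{2*}:N(X')\to N(X)$ has finite rank.
\end{lemma}

\begin{proof}
The difference of the graphs is rationally equivalent to a cycle which does not dominate $X'$. The projection of each of its components lies in a divisor which is smooth at the generic point of that projection. So the cycle is the push-forward of a class $\Xi'$ on $D'\times X$, where $D'$ is a disjoint union of resolutions of divisors in $X'$. For $\alpha\in N(X')$, the projection formula gives
\[\langle f_{1*}\alpha-f_{2*}\alpha,(\Xi,\phi)\rangle=\langle\alpha,(D',(\Xi\circ\Xi')^*\phi)\rangle.\]
Thus the map factors through the dual of the finite space $\cE(D')$.
\end{proof}

Now let a finite group $\Gamma$ permute the variables $x_i$ faithfully, and put $K_0=K^\Gamma$. Then $F$ is also the strict henselization of $K_0$. Its Galois group $\Pi$ over the henselization of $K_0$ surjects onto $\Gamma$; let $\Pi'$ be the kernel. The group $\Pi$ acts isometrically and permutes the derivations. So it acts on all the objects attached above to $X_F$, when $X$ is defined over $K_0$. For smooth projective $X$ over $K_0$, put
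\[\mathcal I(X)=\bigl\{[N(X_F,c)^{\Pi'}]\ :\ c\in\pi_0(X_F)^\Pi,\ \dim N(X_F,c)<\infty\bigr\}\subset\mathcal K_p(\Gamma).\]

\begin{proposition}\label{propinv}
The set $\mathcal I(X)$ is finite and is a stable birational invariant of $X$ over $K_0$.
\end{proposition}

\begin{proof}
Finiteness follows from Proposition \ref{propfin}. By weak factorization \cite{AKMW02}, it suffices to treat $X\times\bP^1$ and the blow-up $\sigma:X'\to X$ of a smooth center $Z$ of codimension at least two. We work over $F$.

We have $\CH_1(X')=\sigma^*\CH_1(X)\oplus\CH_0(Z)$, where a point $z$ corresponds to a line $l_z$ in $\sigma^{-1}(z)$. The inclusions and projections are given by correspondences. Pairing $l_z$ with a weighted divisor gives a function in $\cE(Z)$, by Proposition \ref{propcorr}. All such functions occur, as one sees by weighting the exceptional divisor. Hence the image of $\CH_1(X')$ in $N(X')$ is the direct sum of the image of $\CH_1(X)$ in $N(X)$ and $\bF_p[\pi_0(Z)]$.

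The second component of a rational curve in $c$ is, up to sign, the image of its intersection with the exceptional divisor. So it only involves the set $\pi_0(Z)_c$ of atoms of $Z$ contained in $c$. Conversely, rational curves on $X$ lift to $X'$, and each $l_z$ is a rational curve. Therefore
\[N(X',c)\simeq N(X,c)\oplus\bF_p[\pi_0(Z)_c].\]
In the same way $N(X\times\bP^1,c)\simeq N(X,c)\oplus\bF_p$. These isomorphisms commute with $\Pi$. The $\Pi'$-invariants of a permutation $\Pi$-module form a permutation $\Gamma$-module, so the result follows.
\end{proof}

\section{Proof of Theorem \ref{thgen}}

We separate the proof into six steps.

\medskip
\noindent{\it Step 1: the group $P$.}

Let $V_0=\bF_p^3\oplus\bF_p^3$, with its standard symplectic form $s$. Put $V=\bigoplus_{\gamma\in\Gamma}V_0$ and
\[E=V\oplus V=\textstyle\bigoplus_{\gamma\in\Gamma}E_0=\bF_p^n,\qquad E_0=V_0\oplus V_0.\]
The group $\Gamma$ permutes the summands. A subscript $\gamma$ refers to the summand indexed by $\gamma$. Let $\iota\in k$ be a square root of an integer which is not a square modulo $p$. Then $E\otimes\overline{\bF}_p=V^+\oplus V^-$, where $V^\pm=\{(e,\pm\iota e)\}\simeq V\otimes\overline{\bF}_p$, and Frobenius interchanges $V^+$ and $V^-$.

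Let $\Omega_0$ be the space of alternating forms on $E$ whose restrictions to $V^+$ and to $V^-$ are linear combinations of the $s_\gamma$. The same conditions describe $\Omega_0\otimes\overline{\bF}_p$, which in particular contains all pairings between $V^+$ and $V^-$. Let $\Omega$ be spanned by $\Omega_0$ and the forms $\sum_\gamma\nu_\gamma$, where $\nu$ runs over a basis of the alternating forms on $E_0$. We have
\begin{equation}\label{eqiso}
e,e'\in E,\quad\omega(e,e')=0\ \text{ for all }\omega\in\Omega_0\quad\Longrightarrow\quad e\wedge e'=0.
\end{equation}
Indeed, the hypothesis gives $e^+\otimes e'^-=e'^+\otimes e^-$, and $e^+,e^-\neq0$ if $e\neq0$.

Define $P=E\times\bF_p^{\Omega_0}$ with the product
\[(e,z)(e',z')=\bigl(e+e',\ z+z'+\tfrac12(\omega(e,e'))_{\omega\in\Omega_0}\bigr)\]
and the natural action of $\Gamma$.

Let $T=\mathbb G_m^n$, and regard the $p$-th power map $T\to T$ as an $E$-torsor. For a point $t$ of $T$ and an alternating form $\omega$, put $\omega(t)=\sum_{i<j}\omega_{ij}\{t_i,t_j\}\in K_2/p$. For $\omega\in\Omega_0$, let $\mathcal V_\omega$ be the representation of $P$ induced from the $\omega$-th coordinate character of $\bF_p^{\Omega_0}$. Twisting $\bP(\mathcal V_\omega)$ by the $E$-torsor gives a Severi--Brauer scheme over $T$ of class $\pm\omega(t)$. Let $S\to T$ be their fiber product, and put $S_A=(S\times\Theta_A)/\Gamma$.

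The field $k((A\times P)\rtimes\Gamma)$ is stably isomorphic to $k(S_A)$. To see this, take the sum of $\bigoplus\mathcal V_\omega$, the monomial representation $k^n$ of $E\rtimes\Gamma$, and the monomial representation of $A\rtimes\Gamma$ given by the torus in Definition \ref{defrho}. Its quotient by $A\times\bF_p^{\Omega_0}$ is birational to an $(E\rtimes\Gamma)$-equivariant vector bundle over $T\times\prod\bP(\mathcal V_\omega)\times\Theta_A$. Now apply the no-name lemma.

Let $\beta_\nu\in H^2(E\rtimes\Gamma,k^\times)$ be the corestriction of the class $\nu_1\in H^2(E,k^\times)$. Its restriction to $E$ is $\sum_\gamma\nu_\gamma$. It defines a $\Gamma$-equivariant Azumaya algebra $\mathcal A_\nu$ on $T$. By \eqref{eqiso}, $\nu_1$ inflates to an element of $B_0(P)$. Corestriction preserves $B_0$, by the double coset formula. So, by Theorem \ref{thB}, {\it $\beta_\nu$ gives an unramified Brauer class of $k(S_A)$ for every $A$}.

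\medskip
\noindent{\it Step 2: a rigid point of $T$.}

Let $K$ be generated over $k$ by variables $x_\gamma=(x_{\gamma1},x_{\gamma2},x_{\gamma3})$ and $y_\gamma$ $(\gamma\in\Gamma)$. We apply Section 2 to these $m=4|\Gamma|$ variables. Put
\[\ell'=(x_\gamma,\,y_\gamma^px_\gamma)_{\gamma\in\Gamma},\qquad\ell=(\ell',\iota\ell')\in\cO_K^n.\]
The reduction $d\bar\ell:\kappa^m\to E\otimes\kappa$ of the Jacobian matrix has image $\Lambda=\bigoplus\Lambda_\gamma\subset V^+\otimes\kappa$, where $\Lambda_\gamma=\{(e,y_\gamma^pe):e\in\kappa^3\}$. Viewed in $V_0\otimes\kappa$, the $\Lambda_\gamma$ are pairwise complementary Lagrangian subspaces. In particular $\Omega_0$ vanishes on $\Lambda$.

\begin{lemma}\label{lemrig}
Over any extension of $\kappa$, let $a:Q\to\Lambda$ be a linear surjection and $b$ be a linear map from $Q$ to the scalar extension of $E$. Suppose that $\omega(ae,be')+\omega(be,ae')=0$ for all $e,e'\in Q$ and $\omega\in\Omega$. Then $b=0$. In particular, no non-zero vector is orthogonal to $\Lambda$ for all $\omega\in\Omega$.
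\end{lemma}

\begin{proof}
The pairings between $V^+$ and $V^-$ give $ae\otimes b^-e'=ae'\otimes b^-e$. Since $\dim\Lambda\geq2$, this forces $b^-=0$. Write $a_\gamma,b_\gamma$ for the components in $V^+$, all viewed as maps to $V_0$. The remaining conditions are
\[\textstyle\sum_\gamma(a_\gamma e\wedge b_\gamma e'+b_\gamma e\wedge a_\gamma e')=0,\qquad s(a_\gamma e,b_\gamma e')+s(b_\gamma e,a_\gamma e')=0.\]
Split $Q=\ker a\oplus\bigoplus\Lambda_\gamma$, and let $e'$ run over $\Lambda_\gamma$. If $e\in\ker a$, then $b_\gamma e\wedge e'=0$, so $b_\gamma e=0$. If $e\in\Lambda_{\gamma'}$, then $e\wedge b_{\gamma'}e'+b_\gamma e\wedge e'=0$, so $e\wedge b_\gamma e\wedge e'=0$. As $\dim\Lambda_\gamma=3$, we get $e\wedge b_\gamma e=0$. Thus $b_\gamma$ is a scalar $c_{\gamma\gamma'}$ on $\Lambda_{\gamma'}$. The first condition gives $2c_{\gamma\gamma}=0$. For $\gamma\neq\gamma'$ the second gives $c_{\gamma\gamma'}s(e,e')=0$, so $c_{\gamma\gamma'}=0$.

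For the last assertion, take $Q$ to be the sum of $\Lambda$ and a line, and let $b$ vanish on $\Lambda$.
\end{proof}

Since $p\geq5$, we can choose $\ep,\delta\in k$ and the number $r$ of Section 2 so that
\[\frac{p}{3(p-1)}<v(\ep)<\frac12,\qquad v(\ep\delta)=\frac p{p-1},\qquad|p|r^{-2}<|\ep|^2.\]
Note that $|\delta|<|\ep|$. Define $t^0=(1+\ep\ell_i)_i\in T(K)$.

In a valued field let $U^\lambda\subset K_2/p$ be generated by the symbols $\{1+c,c'\}$ with $v(c)\geq\lambda$. For a henselian field it vanishes when $\lambda>p/(p-1)$. For a strictly henselian field it also vanishes when $\lambda=p/(p-1)$. The Steinberg relation for $-a(1+b)$ gives $\{1+a,1+b\}=-\{1+\frac{ab}{1+a},a(1+b)\}$ in $K_2/p$. Hence, when $|a|,|b|<1$,
\begin{equation}\label{eqsym}
\{1+a,1+b\}\equiv-\{1+ab,a\}\pmod{U^{v(ab)+\min(v(a),v(b))}}.
\end{equation}

\begin{lemma}\label{lemt0}
For $\omega\in\Omega_0$ we have $\omega(t^0)=0$ in $K_2(F)/p$.
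\end{lemma}

\begin{proof}
Number the variables $x_{\gamma i}$ as $x_1,x_2,\ldots$. Each $\ep\ell_i$ is one of them times a $p$-th power. Since $U^{3v(\ep)}=0$, \eqref{eqsym} expresses $\{t_i^0,t_j^0\}$ as $-\{1+\ep^2cx_ax_b,x_a\}$, where $\ell_i\ell_j=cx_ax_b$ and $c$ is a $p$-th power. This changes sign when $a$ and $b$ are interchanged, because $\{1+z,-z\}=0$. It is also additive in $c\in\cO_F$. Lifting $\omega$ to an integral alternating form, we obtain
\[\omega(t^0)=-\textstyle\sum_{a<b}\{1+\ep^2\omega(\partial_a\ell,\partial_b\ell)x_ax_b,\ x_a\}.\]
Since $\omega$ vanishes on $\Lambda$, we have $\omega(\partial_a\ell,\partial_b\ell)\in p\bZ_p[\iota][y]$. So every term vanishes.
\end{proof}

Let $\bar\sigma\in\Gamma$ be the image of $\sigma\in\Pi$. Then $\sigma(t^0)=\bar\sigma^{-1}t^0$, and $t^0$ defines a $K_0$-point in the free part of $T/\Gamma$. Let $\mathcal A^0_\nu$ be the fiber of $\mathcal A_\nu$ at this point; it is a central simple $K_0$-algebra. Let $Y^\circ\to T_{K_0}$ be the fiber product of $S_{K_0}$ and the Severi--Brauer schemes of the algebras $\mathcal A_\nu\otimes(\mathcal A^0_\nu)^{\rm op}$. By Lemma \ref{lemt0}, over $F$ the classes of these factors generate the group of all $\omega(t)-\omega(t^0)$. Thus a point $t$ of $T$ over a field containing $F$ lifts to $Y^\circ$ if and only if
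\begin{equation}\label{eqY}
\omega(t)=\omega(t^0)\quad\text{for all }\omega\in\Omega.
\end{equation}
In that case its fiber is a product of projective spaces.

Let $Y$ be a $\Gamma$-equivariant smooth projective compactification of $Y^\circ$ with strict normal crossing boundary, and let $Y^f$ be the open set where $\Gamma$ acts freely. Let $X_A$ be a smooth projective compactification, over $K_0$, of $X_A^f=(Y^f\times\overline\Theta_A)/\Gamma$. In Steps 3--5 all varieties are considered over $F$.

\medskip
\noindent{\it Step 3: an atom of $Y$ which is moved by every $\gamma\neq1$.}

Let $Y^u$ be the complement of those boundary divisors $D$ for which ${\rm ord}_D(t)\neq0$ in $(\bZ/p)^n=E$. Locally on $Y^u$, each $t_i$ is a unit times a $p$-th power. So a point $z\in Y^u(M)$ has a value $t(z)\in T(M)/p$. It satisfies \eqref{eqY}, because the Brauer group of a regular local ring injects into that of its fraction field.

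For an $r$-field $M\supset F$ and $t\in T(M)$, let $a(t)$ be the matrix $(\partial_jt_i/t_i)$, with columns $a_j(t)$. We use the maximum norm on matrices. Put $a^0=a(t^0)$; then $a^0/\ep$ reduces to $d\bar\ell$. Multiplying $t$ by a $p$-th power changes $a(t)$ by at most $|p|/r<|\ep|$. So we may define $\theta:W(Y)\to\{0,1\}$ by
\[\theta(z)=1\iff z\text{ lies in }Y^u\text{ and }|a(t(z))-a^0|<|\ep|.\]

\begin{lemma}
The function $\theta$ is continuous.
\end{lemma}

\begin{proof}
The map $\{f,g\}\mapsto(\partial_jf\,\partial_lg-\partial_lf\,\partial_jg)/fg$ is a homomorphism $K_2(M)\to M$ with values bounded by $r^{-2}$. Therefore \eqref{eqY} implies
\begin{equation}\label{eqest}
|\omega(a_j(t),a_l(t))-\omega(a_j^0,a_l^0)|\leq|p|r^{-2}\qquad(\omega\in\Omega),
\end{equation}
where $\omega$ is lifted to an integral form. Suppose that $b=a(t)-a^0$ satisfies $0<|b|<|\ep|$. Divide $b$ by its largest entry, reduce, and apply Lemma \ref{lemrig}. We see that the largest of the left sides of \eqref{eqest} equals $|\ep||b|$. So $|b|\leq|p|r^{-2}/|\ep|$, which is smaller than $|\ep|$. This gap shows that $\theta$ is continuous on $W(Y^u)$.

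Now let $z\in W(Y)$ lie on a boundary divisor $D$ with $e={\rm ord}_D(t)\neq0$. For $\omega\in\Omega_0$ we have $\omega(t)=0$ on $Y$, so its residue $t^{\omega(e,\cdot)}$ is a $p$-th power on $D$. By \eqref{eqiso}, the forms $\omega(e,\cdot)$ exhaust the linear forms $\lambda$ with $\lambda(e)=0$. Choose such a $\lambda$ with $\lambda\circ d\bar\ell\neq0$. As the boundary has normal crossings, $t^\lambda$ is a $p$-th power times a unit $f$ at $z$ whose restriction to $D$ is the $p$-th power of a unit. Hence $|\partial_jf/f|<|\ep|$ at $z$, and therefore in a neighborhood of $z$. But $|\lambda a^0|=|\ep|$. So $\theta$ vanishes in this neighborhood.
\end{proof}

For $\gamma\neq1$ we have $|\gamma a^0-a^0|=|\ep|$. Hence
\begin{equation}\label{eqfree}
\theta\cdot\gamma^*\theta=0\qquad(\gamma\neq1).
\end{equation}
Let $\tilde c\in\pi_0(Y)$ be the atom containing the $F$-points of the fiber over $t^0$. Then $\theta=1$ on $\tilde c$. So the $\Gamma$-translates of $\tilde c$ are disjoint, and $\tilde c\subset Y^f(F)$. Moreover $\tilde c$ is stable under $\bar\sigma\circ\sigma$ for each $\sigma\in\Pi$.

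\medskip
\noindent{\it Step 4: the flasque class.}

Put $\widetilde X=Y\times\overline\Theta_A$ and $\widetilde X^f=Y^f\times\overline\Theta_A$, and let $q:\widetilde X^f\to X_A^f$ be the quotient map. The set $\tilde c\times\overline\Theta_A(F)$ is an atom of $\widetilde X$. Let $\theta_0$ be its characteristic function and $c_A$ be its image in $X_A(F)$.

Then $c_A$ is an atom. Indeed, apply Proposition \ref{propcorr} to the closure of the graph of $q$. Since $q$ is proper, the part of this closure over $X_A\setminus X_A^f$ lies over $\widetilde X\setminus\widetilde X^f$, where $\theta_0=0$. So $q_*\theta_0\in\cE(X_A)$ is the characteristic function of $c_A$. Also every $\phi\in\cE(X_A)$ is constant on $c_A$, because $q^*\phi\in\cE(\widetilde X)$. By Step 3, $c_A$ is $\Pi$-stable. For the zero module we take $\overline\Theta_0$ to be a point.

Let $g:\bP^1\to X_A$ be a rational curve in $c_A$. The open set $C^\circ=g^{-1}(X_A^f)$ contains $\bP^1(F)$. Let $\widetilde C$ be the smooth completion of the $\Gamma$-torsor $\widetilde C^\circ=C^\circ\times_{X_A}\widetilde X^f$. Let $\tilde g:\widetilde C\to\widetilde X$ be the induced map, taken with the weight $\psi=\tilde g^*\theta_0$.

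\begin{lemma}\label{lemlift}
{\rm (i)} The rule $g\mapsto(\tilde g,\psi)$ defines a linear injection $N(X_A,c_A)\to N(\widetilde X)$.\\
{\rm (ii)} There is an isomorphism of $\Pi$-modules
\[N(X_A,c_A)\simeq N(X_0,c_0)\oplus\Hom(\Pic\overline\Theta_A,\bF_p),\]
where $\Pi$ acts on the last term through $\Gamma$.
\end{lemma}

\begin{proof}
(i) Only $F$-points contribute to the pairings, so they may be computed over $C^\circ$.

Given $(D,\phi)$ on $X_A$, let $\widetilde D$ be a smooth compactification of $D\times_{X_A}\widetilde X^f$ which maps to $D$ and to $\widetilde X$, and pull back $\phi$. Then $\widetilde C^\circ\times_{\widetilde X}\widetilde D$ is a $\Gamma$-torsor over $C^\circ\times_{X_A}D$, and its intersection class is the pull-back of the one below. Each $F$-point below has exactly one preimage with $\psi=1$. So the two pairings agree, for all $g$.

Conversely, given $(\widetilde D,\phi)$ on $\widetilde X$, we may assume that $\widetilde D$ meets $\widetilde X^f$. After a modification away from $\widetilde X^f$, it maps to $X_A$. Give it there the weight $\phi\theta_0$. Then $C^\circ\times_{X_A}\widetilde D=\widetilde C^\circ\times_{\widetilde X}\widetilde D$, with the same intersection class, and again the pairings agree. Hence the curves $g$ and $(\tilde g,\psi)$ satisfy the same linear relations.

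(ii) The variety $\overline\Theta_A$ is cellular. So a weighted divisor on $\widetilde X$ is a sum of weighted divisors $(\Xi\times\mu,\phi)$ with $\mu\in\CH^i(\overline\Theta_A)$. Those with $i\geq2$ vanish on curves, and those with $i=0$ come from $Y$. For $i=1$, the pairing with $(\tilde g,\psi)$ is $\psi(\tilde g^*\mu)$ times the constant value of $\Xi^*\phi\in\cE(Y)$ on $\tilde c$. Together with (i), for $A$ and for $0$, this shows that
\[g\longmapsto\bigl(\text{projection of }g\text{ to }X_0,\ \ \mu\mapsto\psi(\tilde g^*\mu)\bigr)\]
is a well-defined injection.

It is surjective. Rational curves in $c_0$ lift by means of the identity element of $\Theta_A$. The toric curves in $\{z\}\times\overline\Theta_A$, for $z\in\tilde c$, generate the second summand. Finally, $\sigma\in\Pi$ transforms $(\tilde g,\psi)$ by $\bar\sigma\circ\sigma$, which acts on $\Pic\overline\Theta_A$ as $\bar\sigma$.
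\end{proof}

\medskip
\noindent{\it Step 5: $N(X_0,c_0)$ is finite dimensional.}

By Lemma \ref{lemlift}, we must show that the weighted curves $(\tilde g,\psi)$ span a finite dimensional subspace of $N(Y)$. By \eqref{eqfree}, $\psi=\theta\circ\tilde g$ on $\widetilde C(F)$. We will move these curves into a smooth model and compute the pairing on its special fiber.

The field $F$ is the union of the strict henselizations $F'$ of the fields $k'(x,y)$, where $k'$ is finite over $\bQ_p^{\rm nr}$. Each $F'$ is discretely valued, with residue field $\kappa$ and with a uniformizer $\varpi\in k'$. We write $\cO'$ for its valuation ring. We enlarge $F'$ whenever necessary, so that the data and identities under consideration are defined over it. We use Epp's theorem \cite{Epp73} in the following form. Finitely many given discrete valuation rings over $\cO'$, with residue fields finitely generated over $\kappa$, acquire ramification index one after a finite extension of $k'$ and normalization.

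\smallskip
(a) {\it There is a finite dimensional $N_0\subset N(Y)$ with the following property. Let $g_1,g_2:C\to Y$ send the generic point of an irreducible curve $C$ into $Y^u$ and $Y^\circ$ respectively. If $t(g_1)=t(g_2)$ modulo $p$-th powers, then $(g_1,\psi)-(g_2,\psi)\in N_0$ for every $\psi$.}

Let $Y'$ be a smooth projective compactification of the smooth variety
\[\{(z_1,z_2,\mu)\in Y^\circ\times Y^\circ\times T:\ t(z_1)=\mu^pt(z_2)\},\]
chosen so that the projections extend to $f_1,f_2:Y'\to Y$. The curve $u\mapsto(1+u(\mu-1))^pt(z_2)$ satisfies \eqref{eqY}, so it lifts to $Y^\circ$. The fibers over its two ends are products of projective spaces. Hence Lemma \ref{lemrank} applies, and we let $N_0$ be the image of $f_{1*}-f_{2*}$.

Deform the generic point of $g_1$ to a point of $Y(F(C)[[u]])$ whose generic fiber $z_1$ lies in $Y^\circ$. Then $t(z_1)=t(g_2)$ modulo $p$-th powers. This gives a point of $Y'$ over $F(C)((u))$. Its specialization is a lift of $(g_1,g_2)$ to $Y'$, which proves (a).

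\smallskip
(b) {\it A smooth model of $Y^\circ$.}

Let $\cT$ be the model of $T$ over $\cO'$ with coordinates $\eta_i$, where $t_i=t_i^0(1+\delta\eta_i)$. Its special fiber is $\bA^n_\kappa$. By \eqref{eqsym}, at the generic point of the special fiber the classes $\omega(t)-\omega(t^0)$ lie in $U^{p/(p-1)}$. So they are split by an unramified extension. After a ramified extension of $k'$ of degree $p$ their residues vanish, and they become unramified.

The Azumaya algebras defining $Y^\circ$ therefore extend to reflexive orders on $\cT$ which are Azumaya in codimension one. These orders are locally free, and hence Azumaya, outside a closed subset of codimension at least two in $\cT_s$. Over its complement $\cT'$ we obtain a product of Severi--Brauer schemes $\cY\to\cT'$ with generic fiber $Y^\circ$. The variety $\cY_s$ is smooth, and $\Pic\cY_s$ is finitely generated.

\smallskip
(c) {\it A model of $\widetilde C$.}

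Fix $g$. Represent $t(\tilde g)$ by rational functions $t_i$ on those components of $\widetilde C$ which meet $Y^u$. Let $\Sigma\subset\bP^1_F$ be a finite set of closed points containing the complement of $C^\circ$ and the images of the zeros and poles of the $t_i$.

The field $F$ is defectless, by the Grauert--Remmert stability theorem, and its value group is divisible. So each non-rational point of $\bP^1_F$ has non-rational reduction in a suitable affine coordinate. Hence there is a regular semistable model $\cC$ of $\bP^1$ over some $\cO'$, whose special fiber is a tree of projective lines, in which the non-rational points of $\Sigma$ specialize to non-rational points. The rational points of $\Sigma$ specialize to smooth points. Enlarge $\Sigma$ so that a non-rational point of $\Sigma$ specializes to a non-rational point of each line.

Let $u$ be a coordinate for one of the lines. Choose constants $u_j\in\cO_k$ with distinct residues. In $W(\bP^1)$ they converge to the Gauss norm of $F(u)$, with $\partial_iu=0$. Their lifts with $\psi=1$ have an accumulation point $w\in W(\widetilde C)$, and $\theta(w)=1$. This condition only involves functions defined over $F'$. So, by \eqref{eqfree}, the decomposition group in $\Gamma$ of the valuation $w$ over $F'$ is trivial. By purity of the branch locus, the normalization of $\cC$ in $\widetilde C$ is \'etale over the affine open subscheme obtained by removing the closures of the non-rational points of $\Sigma$.

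By Proposition \ref{propfin}(ii), $\psi$ is constant on the $F$-points which specialize to a given connected component of the special fiber of this \'etale cover. Let $\cU$ be an affine open subscheme of the cover whose special fiber is the union of the connected components where $\psi=1$. We shrink $\cU$ around $\cU_s$ freely, and discard the components of $\widetilde C$ on which $\psi=0$. Then:
\begin{itemize}
\item[--] an $F$-point of $\widetilde C$ has $\psi=1$ if and only if it extends to $\cU(\cO_F)$;
\item[--] each irreducible component of $\cU_s$ is a projective line with finitely many non-rational points removed, and its valuation is one of the $w$ above.
\end{itemize}

\smallskip
(d) {\it There is a morphism $\eta:\cU\to\cT$ with $t(\eta)=t(\tilde g)$ modulo $p$-th powers.}

Put $\xi_i=t_i/t_i^0$. Let $L$ be the henselization of $F(u)$ at one of the valuations $w$. We first prove that
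\begin{equation}\label{eqgood}
\xi_i\in L^{\times p}(1+\delta\cO_L).
\end{equation}
Since $\theta(w)=1$, we have $|\partial_j\xi_i/\xi_i|<|\ep|$. The proof of \eqref{eqest} also applies to the pair of derivations $\partial_j$, $\partial/\partial u$, both of norm at most one. It gives $|\omega(a_j(t),\partial_u\log t)|\leq|p|$. By the last assertion of Lemma \ref{lemrig}, $|\partial_u\xi_i/\xi_i|\leq|p/\ep|<|\ep|$.

By Epp's theorem we may assume that the Kummer extensions given by the $\xi_i$ have ramification index one over $F'$. The usual normal form of such extensions lets us write $\xi_i=1+\alpha_i\eta_i$ up to a $p$-th power. Here $\alpha_i\in\cO_k$, $\eta_i\in\cO_L$, and either $v(\alpha_i)\geq p/(p-1)$ or $d\bar\eta_i\neq0$. The bounds on the derivatives give $|\alpha_i|<|\ep|$.

Let $\alpha$ be an $\alpha_i$ of largest absolute value, and suppose that $|\alpha|>|\delta|$. Rewrite $\xi=1+\alpha\eta$, so that $d\bar\eta\neq0$. By \eqref{eqY} and \eqref{eqsym}, for $\omega\in\Omega$ we have
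\[0=\omega(t)-\omega(t^0)\equiv-\textstyle\sum_{i,j}\omega_{ij}\{1+\ep\alpha\ell_i\eta_j,\ \ell_i\}\]
modulo a deeper step of the filtration. This holds over the henselization of some $F'(u)$. We use the following part of the description of the graded pieces by Bloch and Kato \cite[Corollary 1.4.1]{BK86}. If $0<v(\varpi^N)<p/(p-1)$, the $b_i$ are integral, the $c_i$ are units, and $\sum\{1+\varpi^Nb_i,c_i\}$ lies in the next step of the filtration, then $\sum\bar b_i\,d\bar c_i/\bar c_i$ is a closed form. Since $v(\ep\alpha)<p/(p-1)$, we obtain $\sum\omega_{ij}\,d\bar\ell_i\wedge d\bar\eta_j=0$. Lemma \ref{lemrig} gives $d\bar\eta=0$, a contradiction. This proves \eqref{eqgood}.

Enlarge $F'$ so that \eqref{eqgood} holds over $F'$ for each of the finitely many $w$. By approximation it then holds without henselization. The scheme $\cU$ remains normal and semistable. Let $\cO$ be its local ring at a closed point of $\cU_s$, and let $\xi$ be one of the $\xi_i$.

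The horizontal zeros and poles of $\xi$ through this point are rational points with $\psi=1$. They map to $Y^u$, so their orders are divisible by $p$. The vertical orders are divisible by $p$ by \eqref{eqgood}. At a node there are no horizontal zeros or poles, so $\xi$ is a unit times $\varpi^au^b$, where $u$ is a parameter on one branch. Then \eqref{eqgood} on that branch gives $p\mid a$ and $p\mid b$. In all cases we may thus assume that $\xi\in\cO^\times$.

An element of $\cO/\varpi$ which is a $p$-th power at the generic point of each branch is a $p$-th power. So we may assume that $\xi=1+\varpi^Nc$ with $N>0$ and $c\in\cO$. If $|\varpi^N|>|\delta|$ and $\bar c\neq0$, then \eqref{eqgood} shows that $p\mid N$ and that $\bar c=\bar c_1^{\,p}$ for some $c_1\in\cO$. Dividing by $(1+\varpi^{N/p}c_1)^p$ increases $N$. After finitely many steps we get $\xi\in\mu^p(1+\delta\cO)$ for a rational function $\mu$.

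Let $\lambda^p=\delta$. Since $v(\delta)<p/(p-1)$, the function $\mu$ is unique up to $1+\lambda\cO$, and $(1+\lambda\cO)^p\subset1+\delta\cO$. The local functions $\mu$ therefore generate an invertible fractional ideal near $\cU_s$, and they define a generator of it modulo $\lambda$. As $\cU$ is affine, this generator lifts to a global $\mu$. This proves (d).

Finally, we resolve the nodes of $\cC$ created by the extension of $F'$, and remove a non-rational point from each new line as in (c). Then $\cU$ is again regular and affine. The conclusion of (d), the description of $\psi$, and the description of the components of $\cU_s$ as punctured lines all remain valid.

\smallskip
(e) {\it Computation of the pairing.}

For each weighted divisor $(i:D\to Y,\phi)$, choose a flat model $\cD$ of $i^{-1}(Y^\circ)$ which is proper over $\cY$. By Epp's theorem we may take $\cD_s$ to be generically reduced. A regular $\kappa$-rational point of $\cD_s$ is smooth. So, by Proposition \ref{propfin}(ii), to each irreducible component $Z$ of $\cD_s$ we can attach $\phi_Z\in\bF_p$ such that $\phi=\phi_Z$ on all $F$-points which specialize to a regular point of $\cD_s$ lying on $Z$. Put
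\[{\rm sp}(D,\phi)=\textstyle\sum_Z\phi_Z\,i_*[Z]\in{\rm Div}(\cY_s)/p.\]
Extend this linearly to formal combinations $\Delta$ of weighted divisors. Suppose that $\Delta$ is orthogonal to $N_0$ and that ${\rm sp}(\Delta)\equiv{\rm div}(f)\pmod p$ for a rational function $f$ on $\cY_s$. By (a) and (b), these conditions define a subspace of finite codimension which does not depend on $g$. So it suffices to prove that $\langle(\tilde g,\psi),\Delta\rangle=0$.

For the models $\cD$ occurring in $\Delta$, take the points of $\cD_s$ at which $\cD_s$ is not regular or $\cD_s\to\cY_s$ is not quasi-finite. Let $B\subset\cY_s$ be the union of their images; it has codimension at least two. Let $B'$ be a divisor containing $B$, the images of the $\cD_s$, and the support of ${\rm div}(f)$.

Multiplying $t(\eta)$ by $(1+\lambda b)^p$, with $b\in\cO'^n$, translates $\bar\eta:\cU_s\to\bA^n_\kappa$ by $\bar b^p$. Take $\bar b$ general. Then $\eta$ maps into $\cT'$, the preimage of $B$ in $\bar\eta^*\cY_s$ has codimension at least two, and the preimage of $B'$ contains no fiber over a node or a generic point of $\cU_s$. Since $\cU$ is regular and $t(\eta)$ satisfies \eqref{eqY}, $\eta^*\cY$ is a product of projectivizations of vector bundles. Choose general sections of these bundles on the affine curve $\cU_s$, and lift them to $\cU$. We obtain $g_2:\cU\to\cY$ such that $g_2(\cU_s)$ avoids $B$, and such that only finitely many points of $\cU_s$, none of them a node, map into $B'$. By (a), we may replace $\tilde g$ by $g_2$.

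Consider $\cU\times_\cY\cD$. Near its special fiber, which is finite, it is a local complete intersection in the Cohen--Macaulay scheme $\cU\times_{\cO'}\cD$. So it is flat over $\cO'$ there. As $\cO'$ is henselian, it is the disjoint union of finite flat local schemes and a scheme with empty special fiber. On the latter $\psi=0$, since $\cD\to\cY$ is proper. Take a local piece whose closed point lies on $Z$. All its $F$-points have $\psi\otimes\phi=\phi_Z$, and its other points over $F$ have degree divisible by $p$. So it contributes $\phi_Z$ times its rank. By the projection formula,
\[\langle(g_2,\psi),\Delta\rangle\equiv\deg_\kappa\bigl(\bar g_2^*\,{\rm sp}(\Delta)\bigr)\equiv\deg_\kappa{\rm div}_{\cU_s}(f\circ\bar g_2)\pmod p.\]
On each complete line the divisor of $f\circ\bar g_2$ has degree zero. The points removed from the line are non-rational, so their degrees are divisible by $p$. Hence the right side vanishes modulo $p$. This completes Step 5.

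\medskip
\noindent{\it Step 6: conclusion.}

Let $\rho_0=[N(X_0,c_0)^{\Pi'}]$. By Lemma \ref{lemlift} and Step 5,
\begin{equation}\label{eqend}
\rho_0+\rho_p(A)\in\mathcal I(X_A)\qquad\text{for every }A.
\end{equation}
For each $A\in\mathcal S$, fix a stable isomorphism between $k(S_A)$ and one field $L$ of this family. It carries the unramified classes $(\beta_\nu)_\nu$ to a tuple of elements of $\Br_{\rm nr}(L)$. This group is finite by Theorem \ref{thB}, so only finitely many tuples occur.

The variety $X_A$ is birational to the product, over $K_0(S_A)$, of Severi--Brauer varieties with classes $\beta_\nu-[\mathcal A_\nu^0]$. Brauer equivalent Severi--Brauer varieties are stably birational. Hence the tuple determines $X_A$ up to stable birational equivalence over $K_0$. By Proposition \ref{propinv}, $\bigcup_{A\in\mathcal S}\mathcal I(X_A)$ is finite. The theorem now follows from \eqref{eqend}. \qed

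\section{Proof of Theorem \ref{thmain}}

Let $P$ be the group given by Theorem \ref{thgen} for $\Gamma=C_p\rtimes\bF_p^\times$.

(i) Put $L=\bC(G_0)$. By the no-name lemma, $\bC(G_j)$ is stably isomorphic over $L$ to the function field of a twisted form of $\Theta_A^j$. This is an $L$-torus split by a $\Gamma$-extension. All Sylow subgroups of $\Gamma$ are cyclic. By the theorem of Endo and Miyata \cite[Theorem 1.5]{EM75}, the flasque class of such a torus is invertible. So the torus is a direct factor of a rational variety (see \cite{CTS77}, \cite{Vos98}). Thus $\bC(G_j)=L(Z)$, where $Z\times Z'$ is $L$-rational for some $Z'$. In the tower
\[L\subset L(Z)\subset L(Z\times Z')\subset L(Z\times Z'\times Z)\]
the composite of any two consecutive inclusions is purely transcendental. A functorial invariant therefore gives the middle inclusion a left and a right inverse. Hence it inverts all three inclusions.

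(ii) Let $\chi$ be the character $\left(\begin{smallmatrix}a&b\\0&1\end{smallmatrix}\right)\mapsto a$. As $p\geq5$, we have $\chi\neq\chi^{-1}$. For an $\bF_p[\Gamma/C_p]$-module $M$, let $d(M)$ be the multiplicity of $\chi$ minus that of $\chi^{-1}$. It is additive in exact sequences and vanishes on permutation modules. The Tate cohomology $\widehat H^0(C_p,\cdot)$ of a permutation $\Gamma$-module is a permutation module. So $M\mapsto d(\widehat H^0(C_p,M))$ defines a homomorphism $d':\mathcal K_p(\Gamma)\to\bZ$.

Put $N=\Hom(\Pic\overline\Theta_A,\bZ)$, and let $M$ be the cocharacter lattice of $\Theta_A$. There are exact sequences
\[0\to N\to Q\to M\to0,\qquad0\to Q'\to M\to A\to0,\]
where $Q$ is a permutation lattice and $Q'$ is free. Moreover $H^1(C_p,N)=0$, because $\Pic\overline\Theta_A$ is flasque. Hence $\widehat H^0(C_p,N/p)=\widehat H^0(C_p,N)$, and the sequence
\[0\to\widehat H^{-1}(C_p,A)\to\widehat H^0(C_p,N)\to\widehat H^0(C_p,Q)\to\widehat H^0(C_p,A)\to0\]
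is exact. The norm of $C_p$ kills $A$. So the first term is the module of coinvariants, which is the trivial character, and the last is the module of invariants, which is $\chi$. It follows that $d'(\rho_p(A))=-1$, and so $d'(\rho_p(A^j))=-j$. The classes $\rho_p(A^j)$ are thus pairwise distinct, and Theorem \ref{thgen} gives (ii). \qed

\end{document}
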